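\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}

\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\tO}{\widetilde O}
\newcommand{\cinf}{C^\infty}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}

\begin{document}

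\title[Growth of eigenvalue multiplicities]{The growth of eigenvalue
multiplicities for the Laplacian on an arbitrary closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge2$, with a smooth
Riemannian metric $g$ and Laplacian $\Delta_g\ge0$. The \textit{multiplicity
function} of $g$ is
$$
m_g(\lambda)=\dim\ker(\Delta_g-\lambda^2).
$$
For a generic metric it never exceeds $1$. Along the spectrum of the round
sphere it has order $\lambda^{n-1}$, and on the unit two-sphere it is
asymptotic to $2\lambda$.

The known upper bounds for $m_g$ come from the wave equation. They tie large
multiplicities to the geodesic flow, and through it to the topology of $M$.

\begin{theorem}\label{known}\cite{Ho,DG,SZ}
For every metric, $m_g(\lambda)=O(\lambda^{n-1})$. This improves to
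$o(\lambda^{n-1})$ if the periodic geodesics have measure zero, and also if $g$
is real analytic and $\pi_1(M)$ is infinite.
\end{theorem}

The last assertion follows from Theorem 1.3 of Sogge--Zelditch \cite{SZ} and
the remarks after it, because an eigenspace of dimension $m$ contains a
normalized function with supremum at least $(m/\vol M)^{1/2}$.

Much less is known about when these bounds are attained. The compact rank one
symmetric spaces have multiplicities of order $\lambda^{n-1}$. Zelditch
\cite{Ze} studied whether they are the only metrics of maximal multiplicity
growth, in a strong sense that involves the whole spectrum, and proved that
such a metric must be Zoll. Rotational symmetry, or the arithmetic of a flat
torus, accounts for multiplicities of order about $\lambda^{n-2}$. On a general
manifold of dimension at least three, Colin de Verdi\`ere \cite{CV87} showed
that finitely many eigenvalues can be given any multiplicities. His metric
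depends on the finite list, so the result gives no rate of growth for a fixed
metric.

This paper addresses the problem of how fast $m_g$ can grow for one smooth
metric on a given manifold. We solve it for surfaces, and up to a power of
$\log\lambda$ in all other dimensions.

\begin{theorem}\label{mainthm}
Let $M$ be any closed connected manifold of dimension $n\ge2$.
\begin{enumerate}
\item[(a)] If $n=2$ and $\eps>0$, then every conformal class on $M$ contains a
smooth metric $g$ of area $4\pi$ with
$$
\limsup_{\lambda\to\infty}\frac{m_g(\lambda)}{\lambda}\ge2-\eps .
$$
\item[(b)] If $n\ge3$ and $\omega(\lambda)>0$ tends to zero, however slowly,
then $M$ has a smooth metric $g$ with
$$
m_g(\lambda)\ge\omega(\lambda)\Bigl(\frac{\lambda}{\log\lambda}\Bigr)^{n-1}
$$
for a sequence of $\lambda$ tending to infinity.
\end{enumerate}
\end{theorem}

\begin{corollary}
The bound $m_g(\lambda)=O(\lambda)$ is attained on every closed surface. There
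is no closed manifold of dimension $n\ge2$ on which the exponent $n-1$ in
Theorem \ref{known} can be lowered.
\end{corollary}

Thus multiplicities of maximal order do not force a surface to be Zoll, and
they put no restriction on its topology. By Theorem \ref{known}, the metric in
(a) cannot be real analytic unless $M$ is a sphere or a projective plane. We do
not know whether the logarithm in (b) can be removed. Our eigenvalues form a
sparse sequence, so the question studied in \cite{Ze} is not affected.

The proof begins with a metric that is round outside a small cap, a device also
used in \cite{SZ}. Gaussian beams (see \cite{Ra}) on the great circles that
miss the cap give a space of exponentially accurate quasimodes of dimension
comparable to $\lambda^{n-1}$. We turn many of these into eigenfunctions with a
common eigenvalue, by a conformal change supported in balls so small that most
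great circles miss them as well. The process can then be repeated at a much
higher frequency. The earlier multiplicities are preserved by means of Arnold's
transversality condition, as in \cite{CV88}.

On $S^2$, first order perturbation theory reaches every symmetric form on the
spherical harmonics of degree $k$. On $S^n$ it reaches only about $k^n$ of the
roughly $k^{2n-2}$ directions, which by a count of equations would limit the
multiplicity to about $k^{n/2}$. We obtain the other directions at second
order, from rapidly oscillating perturbations. They are combined with positive
weights, in the manner of Nash \cite{Na}.

\section{Preliminaries}\label{prelim}

Functions are real unless complex ones are displayed. For a Euclidean space $E$
we identify symmetric forms and symmetric operators, and denote the space of
them by $\Sym(E)$.

Put $a=(n-2)/2$. For $f\in C^2(M)$ and $\mu>0$ we have
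\begin{equation}\label{conf}
A_\mu[f]:=e^{(a+2)f}(\Delta_{e^{2f}g}-\mu)e^{-af}=\Delta_g-\mu+V_\mu[f],
\end{equation}
where
$$
V_\mu[f]=-a\Delta_gf+a^2|\nabla f|^2-\mu(e^{2f}-1).
$$
So the multiplicity of $\mu$ for the metric $e^{2f}g$ is the nullity of a
Schr\"odinger operator on the fixed space $L^2(M,g)$.

We compute nullities by the Schur complement. Let $A$ be self-adjoint with
discrete spectrum, let $P$ be its spectral projection for $[-s,s]$, and put
$\bar P=1-P$. For symmetric $V$ with $\norm V\le s/2$, let $G_V$ be the inverse
of $\bar P(A+V)\bar P$ on the range of $\bar P$, extended by zero. Then
$\norm{G_V}\le2/s$. The \textit{reduction} of $A+V$ is the operator
\begin{equation}\label{schur}
T=P(A+V)P-PVG_VVP
\end{equation}
on the range of $P$. The map $x\mapsto\hat x=x-G_VVx$ is an isomorphism from
$\ker T$ onto $\ker(A+V)$. Differentiating in $V$ gives
\begin{equation}\label{hf}
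\pair{DT(\dot V)x,y}=\pair{\dot V\hat x,\hat y},\qquad
\norm{D^lT}\le C_l\,s^{1-l}\quad(l\ge1).
\end{equation}

Distinct positive eigenvalues $\mu_1,\dots,\mu_j$ of $\Delta_g$, with
eigenspaces $N_i$, will be called \textit{stable} if the map
$\cinf(M)\to\bigoplus_i\Sym(N_i)$ that sends $\phi$ to the forms
\begin{equation}\label{stable}
\int_M DV_{\mu_i}[0](\phi)\,uv=-\int_M\phi\,(a\Delta_g+2\mu_i)(uv),
\qquad u,v\in N_i,
\end{equation}
is onto. This is the strong Arnold hypothesis of \cite{CV88} (see also
\cite{GK}), for conformal variations and several eigenvalues at once.

\begin{lemma}\label{correct}
Suppose $\mu_1,\dots,\mu_j$ are stable. There is a finite subset of $M$ such
that, for any neighborhood of it, one can find a finite-dimensional space
$\calV$ of smooth functions supported in that neighborhood and a smooth map
$\calC$ from a neighborhood of $0$ in $C^2(M)$ to $\calV$, with $\calC(0)=0$
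and the following properties. Put $\tilde f=f+\calC(f)$. Then the $\mu_i$ are
stable eigenvalues of $e^{2\tilde f}g$, with unchanged multiplicities, and
\begin{equation}\label{dc}
\norm{D\calC(f)\phi}\le C\max\Bigl|\int_M DV_{\mu_i}[\tilde f](\phi)\,uv\Bigr|,
\end{equation}
where the maximum is over $i$ and unit vectors $u,v\in\ker A_{\mu_i}[\tilde f]$.
\end{lemma}

\begin{proof}
Choose a basis of each $N_i$. Stability says that the functions
$(a\Delta_g+2\mu_i)(uv)$, for all $i$ and all unordered pairs of basis vectors
of $N_i$, are linearly independent. They remain independent on some finite set.
Bump functions near its points span a space on which \eqref{stable} is onto,
and we let $\calV$ be a subspace on which it is bijective.

Let $T_i(f)\in\Sym(N_i)$ be the reduction of $A_{\mu_i}[f]$. The implicit
function theorem gives $\calC$ with $T_i(f+\calC(f))=0$ for all $i$, so the
multiplicities are unchanged. Near $0$, the derivative $(DT_i)_i$ is invertible
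on $\calV$ with bounded inverse. Differentiating the identity and using
\eqref{hf} gives \eqref{dc}. By \eqref{conf} and \eqref{hf}, the derivative
$(DT_i)_i$ at $\tilde f$ is the map \eqref{stable} for the metric
$e^{2\tilde f}g$, so stability persists.
\end{proof}

We shrink the domain of $\calC$ so that its first three derivatives are
bounded.

Next, identify an open ball $\Omega\subset M$ with the complement of a small
closed cap in the unit sphere $S^n$. An \textit{obstacle} is a compact set
$K\subset M$ whose interior contains $M\setminus\Omega$. Then $M\setminus K$ is
also a subset of $S^n$, and we write $K^\flat$ for its complement there. A
metric is \textit{round off $K$} if it agrees with the metric of $S^n$ on
$M\setminus K$. The \textit{shadow} $\sh(K)$ is the probability that a random
great circle meets $K^\flat$. The shadows of shrinking closed neighborhoods of
$K$ tend to $\sh(K)$. Adding a ball of radius $\rho$ to $K$ increases the
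shadow by $O(\rho)$.

From now on $k$ is a large integer, and constants are independent of $k$. We
write $\tO(x)$ for a quantity of norm at most $k^Cx$. A quantity is
\textit{negligible} if it is $O(e^{-Ck})$ for every $C$. Let $X_1,X_2,\dots$ be
the rotation fields of the coordinate planes, so that the Laplacian of $S^n$ is
$\Delta=-\sum X_i^2$. A family of functions depending on $k$ is \textit{tame}
on a subset of $S^n$ if, on that subset,
$$
|X_{i_1}\cdots X_{i_l}u|\le(k+l)^{C(l+1)}\qquad\text{for all }l\ge0 .
$$
A fixed Gevrey function is tame on compact sets. Products and derivatives of
tame families are tame, and so are exponentials of bounded tame families.

\begin{lemma}\label{elliptic}
Suppose $(\Delta+q)u=0$ on a fixed open set $O\subset S^n$, where $q$ is tame
and $\norm u_{L^2(O)}\le1$. Then $u$ is tame on each compact subset of $O$.
\end{lemma}

\begin{proof}
Given $l\ge1$, take open sets $O=O_0\supset\dots\supset O_l$ containing the
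compact set, with successive boundaries at distance at least $c/l$. Let $M_j$
be the largest $L^2(O_j)$ norm of a derivative $X_{i_1}\cdots X_{i_j}u$, and let
$H=(k+l)^C$ come from the tameness of $q$. The $X_i$ commute with $\Delta$, so
the Caccioppoli inequality gives
$$
M_{j+1}\le C\Bigl(lM_j+\sum_{i=0}^j\binom jiH^{i+1}M_{j-i}\Bigr).
$$
By induction $M_j\le(C'lH)^j$ for $j\le l$. Now apply the Sobolev inequality.
\end{proof}

\section{Perturbations and quasimodes on the round sphere}

Let $\calH_k$ be the space of spherical harmonics of degree $k$ on $S^n$. Its
eigenvalue is $\Lambda=\Lambda_k=k(k+n-1)$, its dimension $d_k$ is comparable
to $k^{n-1}$, and its unit vectors are tame. In this section we determine which
forms on $\calH_k$ are produced by conformal changes in very small balls, and
how large those changes must be. The group $O(n+1)$ acts on $\Sym(\calH_k)$
and preserves the Hilbert--Schmidt inner product. The Hilbert--Schmidt and
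operator norms differ by a power of $k$, which will not matter in this section.

\subsection{An oscillatory ansatz}\label{ansatz}
Fix $o\in S^n$, and let $B$ be the closed ball of radius $\rho=k^{-C_0}$ about
$o$. The exponent $C_0\ge2$ depends only on $n$ and is chosen in
\S\ref{synth}. By rescaling a Gevrey bump function we get a tame function
$\beta$, supported in $B$, with $\int\beta^2=1$. Let $r$ be the distance from a
fixed point at distance $\pi/2$ from $o$. Near $o$ it is analytic, and
$|\nabla r|=1$. The wavelength $h$ of our perturbations ranges over
$$
I=\{lk^{-p-3}:\ l=1,\dots,k^3\},
$$
where $p$ is a large constant.

For a real number $z=O(k^2)$ we have
$$
e^{-ir/h}(\Delta+z)e^{ir/h}=h^{-2}\bigl(1-h\calT+h^2(\Delta+z)\bigr),\qquad
\calT=i(2\del_r-\Delta r).
$$
The operator in parentheses has the formal inverse $\sum h^j\calB_j$, where
\begin{equation}\label{recur}
\calB_{-1}=0,\qquad\calB_0=1,\qquad
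\calB_j=\calT\calB_{j-1}-(\Delta+z)\calB_{j-2}.
\end{equation}
Since $\calT$ and $\Delta$ are formally self-adjoint, so is $\calB_j$. It has
order $j$, and is real for even $j$ and imaginary for odd $j$. For $v$
supported in $B$, set
$$
\Psi_zv=\re\Bigl(e^{ir/h}\sum_{j=0}^kh^{j+2}\calB_jv\Bigr).
$$
This function is again supported in $B$.

\begin{lemma}\label{wkb}
Let $v,v'$ be tame on $B$, with $v$ supported in $B$. If $p$ is large enough in
terms of the tameness constants, then $\Psi_zv=\tO(1)$ in each fixed $C^l$
norm, uniformly for $h\in I$. Moreover, up to uniformly negligible errors,
\begin{gather}
(\Delta+z)\Psi_zv=v\cos(r/h),\qquad\int v'\,\Psi_zv=0,\label{wkb1}\\
\int v'\cos(r/h)\,\Psi_zv
=\frac12\sum_{j\le k,\ j\ \mathrm{even}}h^{j+2}\int v'\,\calB_jv.\label{wkb2}
\end{gather}
\end{lemma}

\begin{proof}
The operator $\calB_j$ is a sum of at most $2^j$ words in $\calT$ and
$\Delta+z$. Hence, for $j,l\le k+2$, the derivatives of order $l$ of $\calB_jv$
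are at most $k^{C(j+l+1)}$, with $C$ independent of $p$. This gives the first
assertion. By \eqref{recur}, the error in the first identity of \eqref{wkb1} is
the real part of
$$
e^{ir/h}\bigl(-h^{k+1}\calB_{k+1}v+h^{k+2}(\Delta+z)\calB_kv\bigr),
$$
which is $O(k^{-k})$ for large $p$. The other two errors are sums of integrals
of $h^{j+2}v'\calB_jv$ against $e^{ir/h}$ or $e^{2ir/h}$. Integrating by parts
$k$ times along $\del_r$ shows that they too are $O(k^{-k})$.
\end{proof}

We will apply this lemma to finitely many tame families, whose constants do not
depend on $p$. We fix $p$ large enough for all of them.

There are two basic perturbations. The first is $\beta^2$. At first order it
produces the form
$$
L(u,v)=-\int\beta^2\,(a\Delta+2\Lambda)(uv),\qquad u,v\in\calH_k.
$$
The second, for $n\ge3$, is $\phi_h=-a^{-1}\Psi_{2\Lambda/a}\beta$. Up to a
negligible error it satisfies
\begin{equation}\label{phih}
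DV_\Lambda[0](\phi_h)=-(a\Delta+2\Lambda)\phi_h=\beta\cos(r/h).
\end{equation}
To it we attach the form
\begin{equation}\label{qh}
Q_h(u,v)=\int\bigl(a^2|\nabla\phi_h|^2-2\Lambda\phi_h^2\bigr)uv
-\frac12\sum_{j\le k,\ j\ \mathrm{even}}h^{j+2}Q^{(j)}(u,v),
\end{equation}
where $Q^{(j)}(u,v)=\int\beta u\,\calB_j(\beta v)$ and $\calB_j$ is formed with
$z=-\Lambda$. We will see that $Q_h$ is the second order effect of $\phi_h$.
Both $L$ and $Q_h$ are $\tO(1)$. When $n=2$ we put $\phi_h=0$ and $Q_h=0$.

\subsection{Symmetric forms on spherical harmonics}
We identify an element of $\calH_k\otimes\calH_k$ with its kernel $S(x,y)$.
Suppose $n\ge3$. By the Newell--Littlewood rule (see \cite{KT}), the
complexification of $\calH_k\otimes\calH_k$ is the sum of the irreducible
representations of $O(n+1)$ with two-row diagrams $(2q+b,b)$, where $q,b\ge0$
and $q+b\le k$. Each occurs once, and the symmetric ones are those with $b$
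even. Thus
\begin{equation}\label{decomp}
\Sym(\calH_k)=\bigoplus_{q+b\le k,\ b\ \mathrm{even}}\calS_{q,b},
\end{equation}
with pairwise inequivalent irreducible summands. For $n=2$ the same holds with
$b=0$ only, by the Clebsch--Gordan rule. In all cases
$\calS_{q,0}\cong\calH_{2q}$, and $\calS_{0,0}$ consists of the scalars.

For a unit tangent vector $(x,\xi)$, write
$$
S^{[b]}(x,\xi)=\frac{d^b}{d\theta^b}S(x,\exp_x\theta\xi)\Big|_{\theta=0}.
$$

\begin{lemma}\label{diag}
Every element of $\calS_{q,b}$ vanishes to order at least $b$ on the diagonal.
There is a nonzero $S$ in the complexification of $\calS_{q,b}$ with
$$
\sup|S^{[b]}|\ge k^{-C(b+1)}\norm S.
$$
\end{lemma}

\begin{proof}
Let $\zeta=e_1+ie_2$, let $Z_k(x\cdot y)$ be the reproducing kernel of
$\calH_k$, and put
$$
S_q(x,y)=\int_{S^n}Z_k(x\cdot x')Z_k(y\cdot x')(\zeta\cdot x')^{2q}\,dx'.
$$
This is a highest weight vector of $\calS_{q,0}$. Since $|\zeta\cdot x'|\le1$,
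we have $\norm{S_q}=\tO(1)$. Since $\zeta\cdot\zeta=0$, we can write
$$
S_q=\Phi(t,z,z'),\qquad t=x\cdot y,\quad z=\zeta\cdot x,\quad z'=\zeta\cdot y,
$$
where $\Phi$ is a polynomial that is symmetric and homogeneous of degree $2q$
in $(z,z')$.

We first bound $\Phi(1,1,1)$ from below. With $\nu=(n-1)/2$,
$\alpha_j=(\nu)_j/j!$ and $\alpha'_j=(2\nu)_j/j!$, Dougall's formula for
Gegenbauer polynomials \cite[(18.18.22)]{DL} reads
$$
(C^\nu_k)^2=\sum_{q=0}^k\frac{2q+\nu}{k+q+\nu}\,
\frac{\alpha_{k-q}\,\alpha_q^2\,\alpha'_{k+q}}{\alpha_{k+q}\,\alpha'_{2q}}\,
C^\nu_{2q}.
$$
Each coefficient is at least $k^{-C}$. Now $Z_l$ is a fixed positive multiple
of $(l+\nu)C_l^\nu$, so the coefficient of $Z_{2q}$ in $Z_k^2$ is at least
$k^{-C}$ as well. The function $S_q(x,x)$ equals this coefficient times
$(\zeta\cdot x)^{2q}$. Hence $\Phi(1,1,1)\ge k^{-C}$, which settles the case
$b=0$.

Now let $n\ge3$ and $\zeta'=e_3+ie_4$. Let the root vector
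$$
X=(\zeta\cdot x)\,\zeta'\cdot\del_x-(\zeta'\cdot x)\,\zeta\cdot\del_x
$$
act on the variable $x$ alone. Its norm on $\calH_k$ is at most $4k$. We have
$Xz=0$ and $Xt=D$, where
$D=(\zeta\cdot x)(\zeta'\cdot y)-(\zeta'\cdot x)(\zeta\cdot y)$ and $XD=0$.
Therefore
$$
S:=X^bS_q=D^b\,\del_t^b\Phi,\qquad\norm S\le k^C(4k)^b.
$$
Because $X$ commutes with all positive root vectors, $S$ is zero or a highest
weight vector of weight $(2q+b,b)$. It vanishes to order at least $b$ on the
diagonal, and
$$
S^{[b]}(e_1,e_3)=b!\,\del_t^b\Phi(1,1,1).
$$
Both assertions will follow, the first by irreducibility, once we show that
$\del_t^b\Phi(1,1,1)\ge\Phi(1,1,1)$.

The functions $t,z,z'$ are algebraically independent on $S^n\times S^n$, so the
equation $\Delta_xS_q=\Lambda_kS_q$ is the polynomial identity
$$
(1-t^2)\Phi_{tt}+2(z'-tz)\Phi_{tz}-z^2\Phi_{zz}-nt\Phi_t-nz\Phi_z
=-\Lambda_k\Phi .
$$
Write $\del_t^j\Phi(1,e^\theta,1)=e^{q\theta}\pi_j(\theta)$. By symmetry and
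homogeneity, $\pi_j$ is even. Applying $\del_t^j$ to the identity at $t=1$
gives
\begin{multline*}
-(2j+n)\pi_{j+1}+2(e^{-\theta}-1)(q\pi_{j+1}+\pi_{j+1}')\\
=\pi_j''+(2q+2j+n-1)\pi_j'+(\Lambda_{q+j}-\Lambda_k)\pi_j .
\end{multline*}
The derivative of this equation at $\theta=0$ is
$-2q\pi_{j+1}(0)=(2q+2j+n-1)\pi_j''(0)$. We use it to eliminate $\pi_j''(0)$
from the equation at $\theta=0$, and find
$$
\Bigl(2j+n-\frac{2q}{2q+2j+n-1}\Bigr)\pi_{j+1}(0)
=(\Lambda_k-\Lambda_{q+j})\,\pi_j(0).
$$
For $j<b$ we have $q+j\le k-1$, so
$\Lambda_k-\Lambda_{q+j}\ge2k+n-2\ge2j+n$. Hence
$\pi_{j+1}(0)\ge\pi_j(0)>0$, as required.
\end{proof}

\begin{lemma}\label{components}
The component of $L$ in $\calS_{q,0}$ has norm at least $k^{-C}$. For each
summand $\calS_{q,b}$ with $b\ge2$, there is an $h\in I$ for which the
component of $Q_h$ in $\calS_{q,b}$ has norm at least $k^{-C(b+1)}$.
\end{lemma}

\begin{proof}
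Take $S$ from Lemma \ref{diag}, and rotate it so that $|S^{[b]}|$ is largest at
$(o,\nabla r(o))$. Along the flow of any $X_i$, the function $S^{[b]}$ is a
trigonometric polynomial of degree at most $2k$. By Bernstein's inequality its
Lipschitz constant is at most $Ck\sup|S^{[b]}|$. Since $\rho\le k^{-2}$,
\begin{equation}\label{avg}
\Bigl|\int\beta^2\,S^{[b]}(x,\nabla r)\,dx\Bigr|\ge\tfrac12\sup|S^{[b]}|
\ge k^{-C(b+1)}\norm S.
\end{equation}
If $b=0$, then $\pair{S,L}$ is $-(a\Lambda_{2q}+2\Lambda)$ times this integral,
which proves the first claim.

Let $b\ge2$. Then $S$ vanishes on the diagonal, so it annihilates the first
term of \eqref{qh}. Hence $\pair{S,Q_h}$ is the value of a polynomial $F(h)$ of
degree at most $k+2$, in which $h^{b+2}$ has the coefficient
$-\frac12\pair{S,Q^{(b)}}$. Here
$$
\pair{S,Q^{(b)}}=\int\beta(x)\,\calB_b\bigl(\beta\,S(x,\cdot)\bigr)(x)\,dx .
$$
As $S(x,\cdot)$ vanishes to order $b$ at $x$, only the principal part of
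$\calB_b$ contributes, acting on the Taylor term of degree $b$ in normal
coordinates. That term is a harmonic polynomial, because $S(x,\cdot)$ is an
eigenfunction. So every word in $\calB_b$ containing $\Delta+z$ contributes
zero, and $\pair{S,Q^{(b)}}$ is $(2i)^b$ times the integral in \eqref{avg}.

By Markov's inequality on $[0,k^{-p}]$, differentiation increases the supremum
of a polynomial of degree at most $k+2$ by a factor of at most $2(k+2)^2k^p$.
Applying this $b+2$ times gives $\sup|F|\ge k^{-C(b+1)}\norm S$. Applying it
once, and recalling that $I$ has spacing $k^{-p-3}$, gives
$\sup|F|\le2\max_I|F|$.
\end{proof}

\subsection{Prescribing a form}\label{synth}
Put $\calD_J=\bigoplus_{b\le J}\calS_{q,b}$. When $n=2$, the space $\calD_0$ is
all of $\Sym(\calH_k)$.

\begin{proposition}\label{synthesis}
Let $0\le J\le k$. There are $R_i\in O(n+1)$ and $h_i\in I$, for
$1\le i\le N$, such that the balls $R_iB$ are disjoint, $N\rho\le k^{-1}$, and
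\begin{equation}\label{synthid}
W=\sum_{i=1}^N\bigl(c_i(W)\,R_iQ_{h_i}+l_i(W)\,R_iL\bigr)
\qquad\text{for all }W\in\calD_J.
\end{equation}
Here $c_i$ and $l_i$ are affine functions which, for $\norm W\le1$, satisfy
$$
1\le c_i(W)\le k^{C(J+1)},\qquad|l_i(W)|\le k^{C(J+1)}.
$$
\end{proposition}

\begin{proof}
We begin with a cubature formula. Let $F$ be a polynomial of degree at most
$4k$ on $O(n+1)$, which carries its Haar probability measure. By Bernstein's
inequality, $F$ has Lipschitz constant at most $Ck\sup|F|$, and hence
$\sup|F|\le k^C\int|F|$. Partition the group into cells of diameter at most
$4k^{-C_1}$, each containing a ball of radius $k^{-C_1}$. Let $v_i$ be their
measures, and choose any node $R_i$ in each cell. If $C_1=C_1(n)$ is large,
the Riemann sums of $F$ and of $|F|$ have errors at most $\frac14\int|F|$.
Therefore
$$
\Bigl|\int F-\sum v_iF(R_i)\Bigr|\le\frac13\sum v_i|F(R_i)|.
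$$
By the Hahn--Banach theorem there are weights
$\omega_i\in[\frac23v_i,\frac43v_i]$ such that $\int F=\sum\omega_iF(R_i)$ for
all such $F$.

We take one such formula for each $h\in I$, and put $h_i=h$ at its nodes. The
total number $N$ of nodes is at most a power of $k$ that depends only on $n$.
Fix $C_0$ so that $N\rho\le k^{-C_1-1}$. As $R$ runs over a cell, $Ro$ covers a
ball of radius $ck^{-C_1}$, and $N$ balls of radius $3\rho$ cannot cover it. We
can thus choose the nodes one at a time so that the balls $R_iB$ are disjoint.

For any form $Q$, the operator $W\mapsto\int\pair{W,RQ}\,RQ\,dR$ is symmetric
and commutes with the group. By \eqref{decomp} it acts on $\calS_{q,b}$ as a
scalar. Taking traces shows that this scalar is
$\norm{Q_{q,b}}^2/\dim\calS_{q,b}$, where $Q_{q,b}$ is the component of $Q$.
The integrand is a polynomial of degree at most $4k$ in $R$, so each of our
formulas computes the integral exactly. We apply this on every summand of
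$\calD_J$, with $Q=L$ or $Q=Q_h$ as given by Lemma \ref{components}. The result
is \eqref{synthid} with linear coefficients of norm at most $k^{C(J+1)}$. For
$W\in\calD_0$ only the forms $R_iL$ are used.

It remains to make the $c_i$ positive. The form $\sum_i\omega_iR_iQ_{h_i}$ is
invariant, so it is a scalar of size $\tO(1)$. By the previous paragraph there
is a relation
$$
\sum_i(\omega_iR_iQ_{h_i}+l_i^0R_iL)=0,\qquad l_i^0=\tO(1).
$$
Since $\omega_i\ge k^{-C}$, it suffices to add $k^{C'(J+1)}$ times this
relation, with $C'$ large.
\end{proof}

\subsection{Quasimodes}

\begin{proposition}\label{quasi}
Let $K$ be an obstacle with $\sh(K)<\eps$. There is a $c>0$ such that, for
large $k$, some subspace of $\cinf_0(M\setminus K)$ of dimension at least
$(1-\eps)d_k$ consists of functions with
$$
\norm{(\Delta-\Lambda_k)u}\le e^{-ck}\norm u .
$$
\end{proposition}

\begin{proof}
An oriented great circle $\gamma$ with orthonormal frame $(e,e')$ carries the
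Gaussian beam $u_\gamma$, the $L^2$-normalized multiple of
$(e\cdot x+ie'\cdot x)^k$. At distance $d$ from $\gamma$, the beam and its
gradient are $\tO(\cos^{k-1}d)$. Choose $d>0$ so that the set $\Gamma$ of
circles at distance more than $2d$ from $K^\flat$ has probability
$|\Gamma|>1-\eps$, and put
$$
\Theta=d_k\int_\Gamma\pair{\,\cdot\,,u_\gamma}\,u_\gamma\,d\gamma .
$$
This operator is real, because $\Gamma$ is invariant under reversal. The same
integral over all circles is the identity, by Schur's lemma. So
$0\le\Theta\le1$ and $\tr\Theta=|\Gamma|d_k$. The spectral subspace of $\Theta$
for $[1/k,1]$ therefore has dimension at least $(|\Gamma|-1/k)d_k$.

A unit vector of this subspace is $\Theta v$ with $\norm v\le k$. Hence it is
exponentially small, together with its gradient, within distance $d$ of
$K^\flat$. We multiply it by a fixed cutoff that vanishes near $K^\flat$ and
equals $1$ at distance greater than $d/2$.
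\end{proof}

\section{Eigenvalue multiplicities}

Theorem \ref{mainthm} follows by iterating the next result.

\begin{proposition}\label{step}
Let $0<\eps\le\frac14$. Suppose that $g$ is round off an obstacle $K$ with
$\sh(K)<\eps$, and that $\mu_1,\dots,\mu_j$ are stable eigenvalues of
$\Delta_g$, where $j\ge0$. Then there is a $c>0$, and for each large $k$ there
are $f\in\cinf(M)$ and $t\ge0$, such that $g'=e^{2f}g$ has the following
properties.
\begin{enumerate}
\item[(i)] It is round off an obstacle of shadow less than $\eps$.
\item[(ii)] The multiplicity of $e^{-2t}\mu_i$ for $g'$ equals that of $\mu_i$
for $g$.
\item[(iii)] The multiplicity of $\Lambda_k$ for $g'$ is at least
$(1-\eps)(2k+1)$ if $n=2$, and at least $c(k/\log k)^{n-1}$ if $n\ge3$.
\item[(iv)] The eigenvalues $e^{-2t}\mu_1,\dots,e^{-2t}\mu_j,\Lambda_k$ are
stable.
\end{enumerate}
As $k\to\infty$, we have $t\to0$ and $f\to0$ in $\cinf(M)$.
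\end{proposition}

\begin{proof}
Take $\calV$ and $\calC$ from Lemma \ref{correct}. After enlarging $K$
slightly, we may assume that the functions in $\calV$ are supported in $K$.
Constants may now depend on all of these data.

\medskip\noindent\textit{Step 1. A weight that barely disturbs the old
eigenvalues.}
Choose $\chi_0:M\to[0,1]$, Gevrey on $\Omega$ and equal to $1$ near $K$, whose
support has shadow less than $\eps$. Let $K_1=\{\chi_0=1\}$. The volume measure
of $M\setminus K_1$ can be weakly approximated by finite positive combinations
of point masses. So it can also be approximated by sums
$\sum_{\nu\ge1}\kappa_\nu1_{\{\chi_\nu=1\}}$, where $\kappa_\nu>0$ and the
$\chi_\nu$ are Gevrey functions with values in $[0,1]$, supported in balls of
arbitrarily small total radius. Fix such a finite sum, and put
$$
w=\chi_0^m+\sum_{\nu\ge1}\kappa_\nu\chi_\nu^m,\qquad m=\lfloor c_0k\rfloor,
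$$
where $c_0>0$ is small. The obstacle $K_2=\supp w$ does not depend on $k$, and
we may assume that $\sh(K_2)<\eps$. As $k\to\infty$, the function $w$ converges
in $L^1$ to $1_{K_1}+\sum\kappa_\nu1_{\{\chi_\nu=1\}}$. By \eqref{stable} and
\eqref{dc}, a good enough approximation therefore gives
\begin{equation}\label{neutral}
\norm{D\calC(0)(w-1)}_{C^2}\le\tfrac1{10}
\end{equation}
for large $k$. By the Leibniz rule, $w$ is tame.

We have $|\Delta_g\chi_\nu^m|\le Cm^2\chi_\nu^{m-2}$. Where $\chi_\nu\ge\frac12$
this gives $a|\Delta_g\chi_\nu^m|\le\Lambda\chi_\nu^m$, provided $c_0$ is small.
Elsewhere the left side is exponentially small. Hence, for some $c_1>0$,
\begin{equation}\label{mono}
(a\Delta_g+2\Lambda)w\ge\Lambda w-e^{-c_1k}.
\end{equation}
Decrease $c_1$ so that it also serves as the constant in Proposition
\ref{quasi} for $K_2$, and set
$$
\delta=e^{-c_1k/101},\qquad t_0=\delta^{12},\qquad s=\delta^{18},\qquad
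\tau=\delta^{100}.
$$

For $0\le t\le t_0$ and small $\phi\in C^2(M)$, define
$$
f_t(\phi)=tw+\phi+\calC\bigl(t(w-1)+\phi\bigr).
$$
The function $f_t(\phi)-t$ has the form $\tilde f$ of Lemma \ref{correct}. So
for every metric $e^{2f_t(\phi)}g$, the numbers $e^{-2t}\mu_i$ are stable
eigenvalues with the original multiplicities.

\medskip\noindent\textit{Step 2. Removing eigenfunctions that live on the
obstacle.}
We use spectral averaging, as in Wegner's estimate \cite{We}. Let
$A_t=A_\Lambda[f_t(0)]$. Its derivative in $t$ is a multiplication operator, and
by \eqref{neutral} and \eqref{mono},
$$
-\dot A_t=(a\Delta_g+2\Lambda)\bigl(w+D\calC(0)(w-1)\bigr)+\tO(t_0)
\ge1_{K_1}-\tO(t_0).
$$
Let $P_t$ be the spectral projection of $A_t$ for $[-s,s]$. Choose a smooth
function $\eta$ that vanishes on $[2s,\infty)$, with
$1_{[-s,s]}\le\eta'\le1_{[-2s,2s]}$. By Weyl's law, $A_t$ has $O(k^n)$
eigenvalues below $2s$. Hence $\tr\eta(A_t)=\tO(s)$ and
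$$
-\frac d{dt}\tr\eta(A_t)=-\tr\bigl(\eta'(A_t)\dot A_t\bigr)
\ge\norm{1_{K_1}P_t}^2-\tO(t_0).
$$
Integrating over $[0,t_0]$, we find a $t$ for which
$\norm{1_{K_1}P_t}^2=\tO(s/t_0+t_0)$. We fix this $t$, write $A=A_t$ and
$P=P_t$, and let $E$ be the range of $P$. Thus
\begin{equation}\label{small}
\norm{1_{K_1}P}=\tO(\delta^3),\qquad A=\Delta_g-\Lambda+\tO(t_0).
\end{equation}

Take a fixed cutoff $\chi$ that vanishes near $K$, with $1-\chi$ supported in
the interior of $K_1$. For a unit vector $u\in E$, regard $\chi u$ as a
function on $S^n$. By \eqref{small}, $(\Delta-\Lambda)\chi u=\tO(\delta^3)$ in
$H^{-1}(S^n)$. Since $|\Lambda_l-\Lambda_k|\ge l+k$ for $l\ne k$, the function
$\chi u$ is within $\tO(\delta^3)$ of its projection to $\calH_k$. Taking the
isometric part of this map gives a linear isometry $\iota:E\to\calH_k$ with
\begin{equation}\label{iota}
\norm{\iota u-u}_{L^2(M\setminus K)}+\norm{\iota u}_{L^2(K_1^\flat)}
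=\tO(\delta^3)\norm u .
\end{equation}

Let $E_1\subset E$ be the spectral subspace of $A$ for
$[-k^{-n}\tau,k^{-n}\tau]$. Off $K_2$ we have $A=\Delta-\Lambda$, and
$e^{-c_1k}=\delta\tau<k^{-n}\tau$. So no nonzero quasimode from Proposition
\ref{quasi} is orthogonal to $E_1$, and
\begin{equation}\label{dim}
\dim E_1\ge(1-\eps)d_k.
\end{equation}

\medskip\noindent\textit{Step 3. The reduced operator.}
Let $T(\phi)\in\Sym(E)$ be the reduction of $A_\Lambda[f_t(\phi)]$, viewed as a
perturbation of $A$. It is defined for $\norm\phi_{C^2}\le\delta^{19}$. There
$D^lT=\tO(s^{1-l})$ for $l=1,2,3$, by \eqref{hf}.

Put $J=0$ if $n=2$, and $J=\lfloor c_2k/\log k\rfloor$ if $n\ge3$. We apply
Proposition \ref{synthesis} to $\calD_{2J}$, with $c_2>0$ so small that the
bound on the coefficients is at most $\delta^{-1}$. Write $\beta_i$, $r_i$,
$\phi_i$, $L_i$, $Q_i$ for the translates by $R_i$ of $\beta$, $r$,
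$\phi_{h_i}$, $L$, $Q_{h_i}$. Put $Y_i=\beta_i\cos(r_i/h_i)$, and let
$\psi_i[u]=\Psi_{-\Lambda}(\beta_iu)$, formed with $r_i$ and $h_i$. For $u,v$
tame on $R_iB$, the expression $\pair{Y_iu,\psi_i[v]}$ is symmetric in $u$ and
$v$ up to a negligible error, by \eqref{wkb2}. For unit vectors of $\calH_k$ we
have, again up to a negligible error,
\begin{equation}\label{qi}
Q_i(u,v)=\int\bigl(a^2|\nabla\phi_i|^2-2\Lambda\phi_i^2\bigr)uv
-\pair{Y_iu,\psi_i[v]}.
\end{equation}

We discard the indices with $R_iB\subset K_1^\flat$. For these,
$\iota^*L_i\iota$ and $\iota^*Q_i\iota$ are $\tO(\delta^3)$, by \eqref{iota}
and \eqref{qi}. The remaining balls lie in a fixed compact subset of
$M\setminus K$, and $f_t(0)=tw$ on $M\setminus K$. By Lemma \ref{elliptic}, the
unit vectors of $E$ and of the old kernels $\ker A_{\mu_l}[f_t(0)-t]$ are tame
on these balls. We claim that, for the remaining indices,
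\begin{align}
&DT(0)\phi_i\ \text{ is negligible},\label{t1}\\
&DT(0)\beta_i^2=\iota^*L_i\iota+\tO(\delta^3),\label{t2}\\
&\tfrac12D^2T(0)(\phi_i,\phi_i)=\iota^*Q_i\iota+\tO(\delta^3),\label{t3}\\
&D^2T(0)(\phi_i,\phi_{i'})=\tO(\delta^3)\qquad(i\ne i').\label{t4}
\end{align}

If $f$ is bounded and $f,u,v$ are tame on $R_iB$, then integration by parts
turns $\int DV_\mu[f](\phi_i)uv$ into the integral of $\phi_i$ against a tame
function. This is negligible by \eqref{wkb1}. Applied to the old kernels, it
shows through \eqref{dc} that the derivative of $\calC$ at $t(w-1)$ in the
direction $\phi_i$ is negligible. Applied to $E$, it then gives \eqref{t1}.

A potential of size $\tO(1)$ supported in $K$ has compression $\tO(\delta^6)$ to
$E$, by \eqref{small}. This disposes of the term containing $D\calC$ in
\eqref{t2}, and of the term containing $D^2\calC$ in \eqref{t3} and \eqref{t4}.
Since $f_t(0)=\tO(t_0)$ in $C^2$, \eqref{t2} now follows from \eqref{iota}. In
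the same way, the first term of \eqref{schur} contributes the integral in
\eqref{qi} to \eqref{t3}, and nothing to \eqref{t4}, up to $\tO(\delta^3)$.

For the second term of \eqref{schur}, put
$\dot V_i=DV_\Lambda[f_t(0)](\phi_i)$. By \eqref{phih}, \eqref{wkb1} and
\eqref{small}, a unit vector $u\in E$ satisfies
$$
\dot V_iu=Y_iu+\tO(t_0)=A\psi_i[u]+\tO(t_0).
$$
Now $G_0A=\bar P$, $\norm{G_0}\le1/s$ and $\norm{PA}\le s$. So for unit vectors
$u,v\in E$,
$$
\pair{\dot V_iu,G_0\dot V_{i'}v}
=\pair{A\psi_i[u],\psi_{i'}[v]}+\tO(s+t_0+t_0^2/s)
=\pair{Y_iu,\psi_{i'}[v]}+\tO(\delta^6).
$$
If $i\ne i'$, the last pairing vanishes because the balls are disjoint. This
proves \eqref{t4}. If $i=i'$, then by \eqref{iota} we may replace $u$ by
$\iota u$ at the cost of $\tO(\delta^3)$. By the approximate symmetry noted
above, we may then replace $v$ by $\iota v$. Comparison with \eqref{qi} proves
\eqref{t3}.

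For $W\in\calD_{2J}$ of operator norm at most $1$, define
$$
\phi_W=\sum_i\Bigl(\sqrt{\tau c_i(W)}\,\phi_i+\tau l_i(W)\,\beta_i^2\Bigr),
$$
with the sum over the remaining indices. We assert that
\begin{equation}\label{eff}
\tau^{-1}T(\phi_W)=H+\iota^*W\iota+\calE(W),\qquad
\norm\calE_{C^1}=\tO(\delta),
\end{equation}
where $H=\tau^{-1}A|_E$. To see this, expand $T$ to second order at $0$. There
are $\tO(1)$ indices. Since $c_i\ge1$, the functions $\sqrt{c_i}$ and $l_i$ are
$O(\delta^{-1})$ in $C^1$. The main terms of \eqref{t2} and \eqref{t3},
together with the discarded terms, add up to $\iota^*W\iota$ by
\eqref{synthid}. The discarded terms and the errors in \eqref{t1}--\eqref{t4}
contribute $\tO(\delta^3\delta^{-2})$ to $\calE$ in $C^1$. The quadratic terms
containing some $\beta_i^2$, and the cubic remainder, contribute
$\tO(\tau^{1/2}\delta^{-3}s^{-2})=\tO(\delta^{11})$ in $C^1$. This proves
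\eqref{eff}.

\medskip\noindent\textit{Step 4. A subspace on which the resolvent is large.}
Let $\ell=k^{-n}/(3d_k+3)$. As $\dim E\le d_k$, there is an interval
$[\sigma_1,\sigma_2]\subset[k^{-n},2k^{-n}]$ of length $\ell$ at distance at
least $\ell$ from the spectrum of $H$. For a subspace $U\subset\calH_k$ with
orthogonal projection $\Pi_U$, put
$$
\Gamma_U(\sigma)=\Pi_U\,\iota\,(H-\sigma)^{-1}\iota^*\,\Pi_U\in\Sym(U).
$$
We will find $\sigma\in\{\sigma_1,\sigma_2\}$ and a subspace $U$, of the
dimension required in (iii), such that
\begin{equation}\label{large}
\Sym(U)\subset\calD_{2J},\qquad\norm{\Gamma_U(\sigma)^{-1}}\le C/k.
\end{equation}
If $n=2$, we take $U=\iota E_1$ and $\sigma=\sigma_1$, and use \eqref{dim}.

Let $n\ge3$. For $x\in S^n$, let $U_x\subset\calH_k$ be spanned by the vectors
that represent derivatives of order at most $J$ at $x$. Separation of variables
about $x$ gives $\dim U_x=d_J\ge cJ^{n-1}$. The pairing of an element of
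$\Sym(U_x)$ with a kernel $S$ involves only derivatives of $S$ of order at most
$2J$ at $(x,x)$. So $\Sym(U_x)\subset\calD_{2J}$, by Lemma \ref{diag}.

The average of $\Pi_{U_x}$ over $x$ is the scalar $d_J/d_k$. By \eqref{dim} we
can therefore choose $x$ so that $\Pi_{U_x}\Pi_{\iota E_1}\Pi_{U_x}$ has trace
at least $\frac34d_J$. At least $d_J/2$ of its eigenvalues are then
$\ge\frac12$. The operator $(H-\sigma_1)(H-\sigma_2)$ is positive on $E$, and
at most $9k^{-2n}$ on $E_1$. The resolvent identity gives
$$
\Gamma_{U_x}(\sigma_2)-\Gamma_{U_x}(\sigma_1)
\ge\tfrac19\ell k^{2n}\,\Pi_{U_x}\Pi_{\iota E_1}\Pi_{U_x}.
$$
So for some $c_3>0$, this difference is at least $3c_3k$ on a subspace of
dimension $\ge d_J/2$. Consequently one of the two operators
$\Gamma_{U_x}(\sigma_i)$ has at least $d_J/4$ eigenvalues of modulus at least
$c_3k$. We let $\sigma$ be that $\sigma_i$, and $U$ the span of the
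corresponding eigenvectors. Then \eqref{large} holds.

\medskip\noindent\textit{Step 5. The exact degeneracy.}
Put $\varpi=\Pi_U\iota:E\to U$. For $Z\in\Sym(U)$ with $\norm Z\le\frac12$, the
form $W=Z-\sigma$ lies in the unit ball of $\calD_{2J}$. By \eqref{eff},
$$
\tau^{-1}T(\phi_W)=H_Z+\varpi^*Z\varpi,\qquad H_Z=H-\sigma+\calE(Z-\sigma).
$$
Here $H_Z^{-1}=\tO(1)$. The operator $\Gamma_Z=\varpi H_Z^{-1}\varpi^*$ differs
from $\Gamma_U(\sigma)$ by $\tO(\delta)$, in $C^1$ as a function of $Z$. By
\eqref{large}, the map $Z\mapsto-\Gamma_Z^{-1}$ is a contraction of the ball
$\norm Z\le\frac12$ into itself. Let $Z$ be its fixed point, and put
$f=f_t(\phi_{Z-\sigma})$.

The kernel of $H_Z+\varpi^*Z\varpi$ consists exactly of the vectors
\begin{equation}\label{kernel}
x=H_Z^{-1}\varpi^*\Gamma_Z^{-1}y,\qquad y\in U,
\end{equation}
and these satisfy $\varpi x=y$. So $\Lambda_k$ has multiplicity $\dim U$ for
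$g'$, which is (iii). Property (ii) was noted in Step 1. The function $f$ is
supported in the union of $K_2$ and the remaining balls, and $N\rho\to0$. This
gives (i). Also $f=\tO(t_0)$ in each fixed $C^l$ norm, and $t\le t_0$.

To prove (iv), vary $Z$ in a direction $\dot Z$. The old eigenvalues and their
multiplicities do not change, so the resulting variation of $f$ is annihilated
by the old components of \eqref{stable}. By \eqref{conf} and \eqref{hf}, its new
component is the derivative of $T(\phi_W)$, restricted to the kernel. In the
coordinates $y$ of \eqref{kernel}, where $x=\tO(\norm y)$, this form is
$$
\tau\bigl(\dot Z+\tO(\delta\norm{\dot Z})\bigr).
$$
These forms fill $\Sym(U)$. The old components of \eqref{stable} are jointly
onto by Step 1, so the whole map is onto.
\end{proof}

We can now construct the metrics of Theorem \ref{mainthm}. Fix a small
$\eps>0$. Taking the cap small, we obtain a smooth metric $g_0$ that is round
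off an obstacle $K$ of shadow less than $\eps$. If $n=2$, we identify $\Omega$
with the complement of the cap by isothermal coordinates and stereographic
projection. Then $g_0$ can be chosen in the given conformal class. By making the
conformal factor small on most of $K$, we also arrange that its area is within
$\eps$ of $4\pi$.

Apply Proposition \ref{step} repeatedly, starting from $g_0$ and the empty list
of eigenvalues. This produces metrics $g_j=e^{2f_j}g_{j-1}$, degrees $k_j$,
numbers $t_j$ and constants $c_j>0$. At each stage $c_j$ is known before $k_j$
is chosen. We take $k_j>k_{j-1}$ so large that $\norm{f_j}_{C^j}\le2^{-j}\eps$
with respect to $g_0$, and that $2t_j\Lambda_{k_i}\le2^{-j}$ for $i<j$. If
$n\ge3$ we also require
$$
c_j\Bigl(\frac{k_j}{\log k_j}\Bigr)^{n-1}\ge
\omega(\lambda)\Bigl(\frac\lambda{\log\lambda}\Bigr)^{n-1}
\qquad\text{whenever }\lambda>0,\ |\lambda^2-\Lambda_{k_j}|\le1,
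$$
which is possible because $\omega\to0$.

The metrics $g_j$ converge in $\cinf$ to a metric $g$ conformal to $g_0$. The
eigenvalue created at stage $j$ keeps its multiplicity at every later stage,
and it converges to a number $\lambda_j^2$ with
$|\lambda_j^2-\Lambda_{k_j}|\le1$. Eigenvalues depend continuously on the
metric, so $m_g(\lambda_j)$ is at least that multiplicity. For $n\ge3$ this is
part (b).

For $n=2$ we get $m_g(\lambda_j)\ge(1-\eps)(2k_j+1)$ with $\lambda_j\sim k_j$,
and $g$ has area $4\pi+O(\eps)$. After rescaling to area $4\pi$ we have
$\limsup m_g(\lambda)/\lambda\ge2-O(\eps)$. Since $\eps$ was arbitrary, part (a)
follows, and the proof of Theorem \ref{mainthm} is complete.

\end{document}
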